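\documentclass[10pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\P{\mathbb P}
\def\K{\mathcal K}
\def\I{\mathcal I}
\def\e{\epsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title{H\"older dependence of K\"ahler-Einstein metrics on the moduli of $\Q$-Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Gromov-Hausdorff distance between K\"ahler-Einstein $\Q$-Fano varieties is H\"older continuous on the whole K-moduli space. Once isometric varieties are identified, it is bi-H\"older equivalent to a semialgebraic distance. No assumption is made on smoothability or on automorphism groups.
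\end{abstract}

\section{Introduction}

Spotti, Sun and Yao \cite{SSY} proved that a K-polystable $\Q$-Fano variety $X_0$ with a $\Q$-Gorenstein smoothing carries a K\"ahler-Einstein (KE) metric. They also proved that, when $\Aut(X_0)$ is discrete, this metric is the Gromov-Hausdorff limit of the KE metrics on the smooth fibers. Li, Wang and Xu \cite{LWX} obtained the corresponding continuity for arbitrary automorphism groups, still in the smoothable case.

Much is now known without smoothability. Existence is equivalent to K-polystability for all $\Q$-Fano varieties \cite{Ber,LTW,Li2,LXZ}. Pan and Trusiani \cite{PT} proved uniform estimates for KE potentials in families with singular general fiber. Following Sz\'ekelyhidi \cite{Sz} and Fu, Guo and Song \cite{FGS}, Guo, Song and Sturm \cite{GSS} showed that singular KE metrics define RCD spaces and satisfy the partial $C^0$ estimate of Donaldson and Sun \cite{DS}. These results give no rate for the variation of the metric space with the complex structure. As far as we know, rates across a degeneration have been available only in special cases, through gluing constructions such as \cite{Sp,BR}. In this article we show that the variation is always governed by a power law, from above and from below.

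We first fix the terminology. A \emph{$\Q$-Fano variety} is a normal complex projective variety $X$ with klt singularities and $-K_X$ ample. A \emph{KE metric} on $X$ is a positive current $\omega\in2\pi c_1(X)$ with bounded potentials which is a smooth K\"ahler metric with $\mathrm{Ric}\,\omega=\omega$ on $X^{reg}$. It is unique up to $\Aut_0(X)$ \cite{BBEGZ}. We regard $X$ as a metric space by completing $(X^{reg},\omega)$.

Fix the dimension $n\ge2$ and the volume $V=(-K_X)^n$. The K-polystable $\Q$-Fano varieties with these invariants are parametrized by a projective scheme $M$, the \emph{K-moduli space} \cite{LXZ,Xu}. We write $X_p$ for the variety corresponding to $p\in M$, and $d_M$ for the chordal distance given by a projective embedding of $M$. Our main result is the following.

\begin{thm}\label{main}
There are constants $C,\alpha>0$ such that
\begin{equation}\label{upper}
d_{GH}(X_p,X_q)\le C\,d_M(p,q)^\alpha\qquad\text{for all }p,q\in M.
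\end{equation}
Moreover, there is a continuous semialgebraic map $\Psi$ from $M$ to a Euclidean space, whose fibers have at most $2^n$ points, such that
\begin{equation}\label{two}
C^{-1}|\Psi(p)-\Psi(q)|^{1/\alpha}\le d_{GH}(X_p,X_q)\le C|\Psi(p)-\Psi(q)|^\alpha\qquad\text{for all }p,q\in M.
\end{equation}
\end{thm}

Some remarks are in order. First, (\ref{two}) says that the space of isometry classes of these varieties, with the distance $d_{GH}$, is bi-H\"older homeomorphic to a compact semialgebraic set. A finite identification is unavoidable, since a variety is isometric to its complex conjugate. Second, the estimates are uniform on all of $M$, including the non-smoothable components and the points where the automorphism group jumps. Third, the exponent comes from \L ojasiewicz inequalities, and we do not compute it.

For one-parameter families we obtain the following strengthening of the convergence statement in \cite[Theorem 1.1]{SSY}.

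\begin{cor}\label{family}
Let $\mathcal X\to\mathbb D$ be a $\Q$-Gorenstein family of $\Q$-Fano varieties over a disc, with $X_0$ K-polystable. For small $t$ let $\hat X_t$ be the K-polystable degeneration of the K-semistable variety $X_t$; if $\Aut(X_0)$ is discrete then $\hat X_t=X_t$. Then for small $s,t$,
$$d_{GH}(\hat X_s,\hat X_t)\le C|s-t|^\alpha,$$
where $\alpha>0$ depends only on $n$ and $V$. Unless $\hat X_t\cong X_0$ for all small $t$, there are also $c,A>0$ such that $d_{GH}(\hat X_t,X_0)\ge c|t|^A$ for small $t$.
\end{cor}

The convergence in \cite{DS,SSY} also remembers the complex structure. To quantify this we use the following notion, in which $m$ is the KE volume normalized to have mass one.

\begin{defn}
Let $(X,g,J)$ and $(X',g',J')$ be KE varieties in $M$. A \emph{$\delta$-comparison} from $X$ to $X'$ consists of an open set $U\subset X^{reg}$, a smooth open embedding $F:U\to X'^{reg}$ and a function $\chi\in C_c^\infty(U,[0,1])$ such that
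$$\int_X(|\nabla\chi|^2+1-\chi)\,dm\le\delta,\qquad \sup_U\sum_{j=0}^2|\nabla^j(F^*g'-g)|\le\delta.$$
It is \emph{complex} if also $|F^*J'-J|\le\delta$ on $U$.
\end{defn}

\begin{thm}\label{refined}
There are $C,\alpha>0$ such that the following hold for small $\delta>0$.
\begin{enumerate}
\item If $d_M(p,q)\le\delta$, there is a complex $C\delta^\alpha$-comparison from $X_p$ to $X_q$.
\item If there is a complex $\delta$-comparison from $X_p$ to $X_q$, then $d_M(p,q)\le C\delta^\alpha$.
\end{enumerate}
\end{thm}

We now outline the paper and the proofs. In Section \ref{s2} we show that algebraic neighborhoods of the singular set have polynomially small capacity for the KE metric, uniformly on $M$. The inputs are the theorems of \cite{GSS} and a polynomial bound on Bergman metrics. The idea of getting such a bound by iterating effective finite generation \cite{Li1} is due to Guo, Ko\l odziej, Song and Sturm \cite{GKSS}.

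In Section \ref{s3} we prove a perturbation theorem. A K-semistable variety at distance $\e$ from a KE variety carries a nearby KE metric, provided that the non-zero singular values of the infinitesimal action at its Hilbert point exceed a small power of $\e$. As in the smooth theory \cite{LS}, we solve the equation modulo a finite dimensional space and remove the obstruction with the Futaki invariant. Schauder theory is not available. We replace it by the observation that the nonlinear term has a sign, so that its $L^1$ norm can be computed by integration by parts. A related use of this sign and of the segment inequality, on a fixed manifold, appears in \cite{GSS2}.

In Section \ref{s4} we prove the theorems above. Given nearby points of $M$, we move their Hilbert points slightly so that they lie over the same point of $M$ and satisfy the hypothesis of the perturbation theorem. The two new varieties are then both KE, hence isomorphic. For the lower bound we show that an almost parallel complex structure is close to a parallel one on a nearby variety. The Appendix contains two uniform integrability estimates.

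\section{Uniform embeddings and polynomial bounds near the singular set}\label{s2}

The letters $c$ and $A,C$ denote small and large positive constants. They depend only on $n$, $V$ and choices made once and for all, and may change from line to line. The parameters $\e,\delta,\eta$ are assumed to be smaller than such a constant. We write $dd^c=\sqrt{-1}\partial\bar\partial$ and $\Delta=\mathrm{tr}_\omega dd^c$. Unless indicated, norms refer to the KE metric and to $m$.

\subsection{Known results}

K-semistable $\Q$-Fano varieties of dimension $n$ with volume bounded below form a bounded family \cite{Jia}. We use the following facts from the construction of $M$; see \cite{Xu}. For $\ell$ sufficiently divisible, $L=-\ell K_X$ is very ample on every K-semistable $X$ of volume $V$. The images $X_z\subset\P^N$ of the embeddings by $|L|$ are parametrized by a locally closed subset $Z$ of a finite union of Hilbert schemes, which we give the reduced structure. The universal family is $\Q$-Gorenstein, and there is a morphism $\pi:Z\to M$ sending $z$ to the unique K-polystable degeneration of $X_z$. The variety $X_z$ is K-polystable exactly when the $GL_{N+1}$-orbit of $z$ is closed in $Z$.

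\begin{thm}[{\cite[Corollaries 1.1, 1.2 and Theorem 1.4]{GSS}}]\label{gss}
Let $X$ be a KE variety in $M$.
\begin{enumerate}
\item The completion of $(X^{reg},\omega)$ is a non-collapsed $RCD(1,2n)$ space homeomorphic to $X$. Its metric regular set is $X^{reg}$.
\item There is $\ell_0=\ell_0(n,V)$ such that $L_0=-\ell_0K_X$ is Cartier and, for every $k\ge1$, an orthonormal basis of $H^0(X,L_0^k)$ for $k^n\int|\cdot|^2dm$ satisfies $C^{-1}\le\sum|\sigma_i|^2\le C$.
\end{enumerate}
\end{thm}

By standard RCD theory, the diameter is at most $C$, balls of radius $r\le1$ have measure comparable to $r^{2n}$, and the Sobolev, Poincar\'e and segment inequalities hold with uniform constants (see \cite{Deng}). Functions with bounded Laplacian are locally Lipschitz \cite{JiR}. The singular set has zero capacity, so it is removable for bounded subsolutions \cite{Sz}. If $G=(-\Delta)^{-1}$ on functions of mean zero, Moser iteration gives
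\begin{equation}\label{green}
\|Gk\|_\infty+\|\nabla Gk\|_2\le C\|k\|_{n+1}.
\end{equation}
If $f$ is a sum of eigenfunctions of $-\Delta$ with eigenvalues at most $2$, heat flow regularization gives
\begin{equation}\label{eig}
|f|+|\nabla f|+|\Delta f|\le C\|f\|_2.
\end{equation}

Since $X^{reg}$ admits a complete K\"ahler metric, the $L^2$ theorems of H\"ormander and Skoda hold on it \cite{Dem}, and holomorphic sections extend to $X$ by normality. In particular, for a section $s$ of $L^k$ with $k\geq1$,
\begin{equation}\label{hor}
\dist_{L^2}\big(s,H^0(X,L^k)\big)\le C\|\bar\partial s\|_2.
\end{equation}

We refer to each of the following facts as \emph{the \L ojasiewicz inequality} \cite[\S2.6]{BCR}. Let $f$ be a continuous semialgebraic function on a compact semialgebraic set. Then $f$ is H\"older continuous. If $f$ has a zero, then $\dist(\cdot,\{f=0\})\le C|f|^c$. If $h$ is continuous and semialgebraic on $\{f\ne0\}$, then $f^Ah$ extends continuously by zero for some integer $A$.

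\subsection{Finite generation and compactness}

Take $\ell_0$ sufficiently divisible and $\ell=(n+1)\ell_0$. Give $H_k=H^0(X,L^k)$ the squared norm $k^n\int|\cdot|^2dm$. Let $B_k$ be its Bergman function, and let
$$\omega_k=\omega+(k\ell)^{-1}dd^c\log B_k$$
be the normalized pull-back of the Fubini-Study metric.

\begin{lem}\label{division}
For $j\ge2$ the multiplication $H_k^{\otimes j}\to H_{jk}$ is surjective, and the quotient norm is equivalent to the norm of $H_{jk}$, with a constant $C_j$ independent of $k$ and $X$. Consequently $\omega_{2^i}\le C^i\omega_1$ for all $i\geq0$.
\end{lem}

\begin{proof}
Multiplication maps are bounded, by Cauchy-Schwarz and the upper bound in Theorem \ref{gss}(2). Let $\sigma_i$ be an orthonormal basis of $H^0(L_0^k)$, and let $s\in H^0(L_0^{qk})$ with $q\ge n+2$. Since $-K_X+(q-n-2)kL_0$ has positive curvature, Skoda's theorem gives $s=\sum\sigma_i\tau_i$ with
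$$\int\sum|\tau_i|^2\,|\sigma|^{-2(n+1)}dm\le(n+1)\int|s|^2|\sigma|^{-2(n+2)}dm.$$
Here $|\sigma|^2=\sum|\sigma_i|^2$ is bounded above and below. Applying this for $q=j(n+1),\dots,n+2$, we lift $s\in H_{jk}$ to an element of $H^0(L_0^k)^{\otimes(j-1)(n+1)}\otimes H_k$ of norm at most $C_j\|s\|$. Multiplying the first factors in groups of $n+1$ gives a bounded lift to $H_k^{\otimes j}$.

The quotient norm on $H_{2k}$ induces the form $\omega_k$. Equivalent Hermitian norms define equivalent Fubini-Study metrics, with a constant independent of the dimension. Hence $\omega_{2k}\le C\omega_k$.
\end{proof}

Put $\theta=\ell^{-1}dd^c\log|a|^2$ on $\P^N$. If $X_z$ is KE we write $\omega=\theta+dd^c\phi$.

\begin{lem}\label{grad}
For $s\in H_k$ we have $|s|+|\nabla s|\le C_k\|s\|_2$. If $\osc\phi\le K$, then $\theta\le C(K)\omega$.
\end{lem}

\begin{proof}
Theorem \ref{gss}(2) bounds $|s|$. Affine coordinates are harmonic, hence locally Lipschitz, so $\mathrm{tr}_\omega\theta$ is bounded. Thus $\Delta\phi$ is bounded, $\phi$ is Lipschitz and $|\nabla s|$ is bounded. Moser iteration for $\Delta|\nabla s|\ge-C_k|\nabla s|$ now gives the uniform bound, as in \cite{DS}. For the last statement apply this to the coordinate sections, for which $\sum|s_i|^2$ is a constant multiple of $e^{-\ell\phi}$.
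\end{proof}

Let $\K\subset Z$ be the set of points obtained by embedding a KE variety with an orthonormal basis of $H_1$. Then $\pi(\K)=M$. For $x\in\K$ we have $\theta=\omega_1$ on $X_x$, so
\begin{equation}\label{basic}
\osc\phi\le C,\qquad\theta\le C\omega.
\end{equation}
By Lemma \ref{division}, every section of $L^k$ is the restriction of a polynomial. Moreover, if $I_k(x)$ is the degree $k$ part of the ideal of $X_x$, every polynomial $Q$ of degree $k$ satisfies
\begin{equation}\label{ideal}
\dist(Q,I_k(x))\le C_k\|Q\|_{L^2(X_x)}.
\end{equation}

The next proof adapts the normality argument of \cite{DS}.

\begin{prop}\label{compact}
The closure of $\K$ in the Hilbert scheme is contained in $Z$.
\end{prop}

\begin{proof}
Let $x_i\in\K$ converge, write $X_i=X_{x_i}$, and let $X_\infty$ be the limit scheme. Its support is the Hausdorff limit of the $X_i$ and has pure dimension $n$. By (\ref{ideal}), a polynomial vanishing on this support lies in the ideal of $X_\infty$. So $X_\infty$ is reduced. For the same reason it lies in no hyperplane.

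Over compact subsets of $X_\infty^{reg}$ the $X_i$ converge smoothly. We have $m_i=|\tau_i|^{2/\ell}$ for a trivializing holomorphic section $\tau_i$ of $K_{X_i}^\ell\otimes L$. The mean value inequality therefore bounds $m_i/\theta^n$ on these subsets, and by (\ref{basic}) $\omega_i$ is uniformly equivalent to $\theta$ there. After passing to a subsequence, $\tau_i$ converges to a nowhere vanishing section on $X_\infty^{reg}$, and $\omega_i$ converges to a KE metric on $X_\infty^{reg}$ with bounded potential and finite volume.

Let $Q$ be a polynomial with $|Q|_{FS}\le1$ that does not vanish identically on $X_\infty$. Put $v=\log(1-\log|Q|^2_{FS})$. By (\ref{basic}), $\Delta v\le C_Q-|\partial v|^2$ on $X_i$, and $v\le C_Q$ on a ball of definite radius. Integration and the Poincar\'e inequality bound $v$ in $W^{1,2}(X_i)$, uniformly in $i$. Hence $m_i\{|Q|\le\eta\}\to0$ as $\eta\to0$, uniformly in $i$. Since $m_i\ge c\theta^n$, $Q$ cannot vanish on a component of $X_\infty$. Thus $X_\infty$ is irreducible.

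Now let $Q$ vanish on the singular set of $X_\infty$. Functions of $v/T$ give cutoffs $\chi$, supported away from $\{Q=0\}$, with $\int(|\nabla\chi|^2+1-\chi)dm_i\le C_QT^{-2}$. Let $s$ be a section of $\mathcal O(k)$ on the normalization of $X_\infty$. Transplant $\chi s$ to $X_i$, apply (\ref{hor}) and (\ref{ideal}), and let $i\to\infty$. We find that $s$ is at $L^2$ distance $O(1/T)$ from the polynomials of degree $k$. As $T$ is arbitrary, $s$ is a polynomial. So $X_\infty$ is normal.

The limit of $\tau_i$ shows that $-\ell K_{X_\infty}\cong\mathcal O(1)$, and finiteness of the volume shows that $X_\infty$ is klt \cite{EGZ}. It is KE, so it is K-polystable \cite{Ber}.
\end{proof}

\subsection{Polynomial bounds}

Fix $d_0$ so large that $z\mapsto I_z:=I_{d_0}(z)$ embeds the Hilbert scheme in a Grassmannian and $I_z$ generates the ideal sheaf of $X_z$. We identify $z$ with the orthogonal projection onto $I_z$, which gives a meaning to $|x-z|$. Points of different Hilbert schemes are kept a fixed distance apart. By Proposition \ref{compact} we can fix a compact semialgebraic set $Z_0$ with $\K\subset Z_0\subset Z$.

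For an orthonormal basis $Q_i$ of $I_z$, let $\rho=\rho_z$ be the sum of the squared Fubini-Study norms of the minors of size $N-n$ of $(\partial Q_i/\partial a_j)$. This is a smooth semialgebraic function of $(z,a)$. On $X_z$ it vanishes exactly at the singular points.

The isomorphism $-\ell K_{X_z}\cong\mathcal O(1)$ defines a volume form $\mu_z$ with Ricci form $\theta$, up to a constant factor. We choose the factor continuously and semialgebraically in $z$. With $\MA(\psi)=(\theta+dd^c\psi)^n/\int_{X_z}\theta^n$, the KE equation is $\MA(\phi)=e^{-\phi}\mu_z$, and this normalizes $\phi$.

In the next lemma the constants also depend on the number of derivatives. We only use a bounded number of them.

\begin{lem}\label{charts}
Let $x,z\in Z_0$.
\begin{enumerate}
\item Near a point with $\rho\ge\eta$, $X_z$ is a graph with bounded slope over a ball of radius $\eta^A$ in its tangent space, and $\eta^A\le\mu_z/\theta^n\le\eta^{-A}$ there.
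\item If $|x-z|\le\e\le\eta^A$, nearest point projection is an open embedding $F:X_x\cap\{\rho_x>\eta\}\to X_z^{reg}$ whose image contains $X_z\cap\{\rho_z\ge2\eta\}$. It differs from the inclusion in $\P^N$, with derivatives, by at most $\e^c\eta^{-A}$, and $|F^*\mu_z/\mu_x-1|\le\e^c\eta^{-A}$.
\item If $X_z$ is KE with $\osc\phi\le C$, then $c\theta\le\omega\le C\rho^{-A}\theta$, and the derivatives of $\phi$ in the charts of (1) are at most $\eta^{-A}$.
\end{enumerate}
\end{lem}

\begin{proof}
At a point with $\rho\ge\eta$ some minor has size at least $c\eta^{1/2}$. By the implicit function theorem, the corresponding $N-n$ equations define a graph over a ball of radius $\eta^A$. Changing the equations by $\e$ changes the graph by at most $\e\eta^{-A}$. A variety of pure dimension $n$ which satisfies these equations and meets the graph coincides with it locally. By flatness $X_z$ is Hausdorff continuous in $z$, hence H\"older continuous by the \L ojasiewicz inequality, so the nearby variety does meet its graph. This proves the geometric claims in (1) and (2).

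The function $\mu_z/\theta^n$ is positive, continuous and semialgebraic where $\rho>0$. The \L ojasiewicz inequality gives its bounds and the H\"older continuity of $\rho^A\mu_z/\theta^n$. This proves the claims about $\mu_z$.

For (3), Lemma \ref{grad} gives $\omega\ge c\theta$. Since $\omega^n\le C\mu_z\le C\rho^{-A}\theta^n$, the upper bound follows. The constant in the interior Calabi estimate is polynomial in the ellipticity ratio and the inverse radius; apply \cite[Theorem 1.1]{SW} to the flow $(1-t)\omega$. Schauder estimates on balls of radius $\eta^A$ then bound the higher derivatives.
\end{proof}

The following proposition is proved in the Appendix.

\begin{prop}\label{app}
Let $z\in Z_0$.
\begin{enumerate}
\item $\mu_z\{\rho_z\le\eta\}\le C\eta^c$.
\item If $h\mu_z$ is a probability measure with $\|h\|_{L^2(\mu_z)}\le K$, then the $\theta$-psh solution of $\MA(\psi)=h\mu_z$, $\sup\psi=0$, satisfies $\|\psi\|_\infty\le C(K)$.
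\end{enumerate}
\end{prop}

In particular $\mu_z(X_z)$ is bounded above and below. For $x\in\K$ it follows that $|\phi|\le C$ and that $m$ is uniformly equivalent to $\mu_x$.

Fix a smooth function $\zeta:\R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put $\chi_\eta=\zeta(\rho/\eta)$.

\begin{prop}\label{cap}
For $x\in\K$ we have $\displaystyle\int_{X_x}\big(|\Delta\chi_\eta|+|\nabla\chi_\eta|^2+1-\chi_\eta\big)dm\le C\eta^c$.
\end{prop}

\begin{proof}
The last term is bounded by Proposition \ref{app}(1). Choose $A$ with $dd^c\log\rho\ge-A\theta$, and put
$$\Theta_\eta=(A+1)\theta+dd^c\log(\rho+\eta).$$
This is a smooth closed positive form in a fixed class. On $\{\eta\le\rho\le2\eta\}$ it dominates a fixed multiple of each of $\theta$, $A\theta+dd^c\log\rho$ and $\sqrt{-1}\partial\log\rho\wedge\bar\partial\log\rho$. Hence $\pm dd^c\chi_\eta$ and $\sqrt{-1}\partial\chi_\eta\wedge\bar\partial\chi_\eta$ are at most $C(1-\chi_{2\eta})\Theta_\eta$. It suffices to bound $\int(1-\chi_{2\eta})\Theta_\eta\wedge\omega^{n-1}$.

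Let $k=2^i$. The potential of $\omega_k-\omega$ is $O(2^{-i})$. Integration by parts gives
$$\Big|\int(1-\chi_{2\eta})\Theta_\eta\wedge(\omega^{n-1}-\omega_k^{n-1})\Big|\le C2^{-i}\sum_{j=0}^{n-2}\int\Theta_{2\eta}\wedge\Theta_\eta\wedge\omega^j\wedge\omega_k^{n-2-j}\le C2^{-i}.$$
Thus, by Lemma \ref{division},
\begin{equation}\label{capineq}
\int(1-\chi_{2\eta})\Theta_\eta\wedge\omega^{n-1}\le C2^{-i}+C^i\int_{\{\rho\le4\eta\}}\Theta_\eta\wedge\theta^{n-1}.
\end{equation}

Let $E_{z,\eta}$ be the set of linear subspaces of codimension $n-1$ that meet $X_z\cap\{\rho_z\le4\eta\}$. The integral of $\Theta_\eta$ over a linear curve section of $X_x$ is a fixed number. By Crofton's formula, the last integral in (\ref{capineq}) is therefore at most $C$ times the measure of $E_{x,\eta}$ in the Grassmannian.

Let $r(\eta)$ be the supremum, over $z\in Z_0$, of the radii of balls contained in $E_{z,\eta}$. The singular set of $X_z$ has dimension at most $n-2$, so $E_{z,0}$ has empty interior. By compactness $r(\eta)\to0$ as $\eta\to0$, and since $r$ is semialgebraic, $r(\eta)\le C\eta^c$. The set $E_{z,\eta}$ lies within distance $Cr(\eta)$ of its boundary, which is a semialgebraic set of positive codimension and bounded complexity. So its measure is at most $Cr(\eta)$ \cite[Chapter 5]{YC}.

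The right side of (\ref{capineq}) is now at most $C2^{-i}+C^{i+1}\eta^c$. Take $i$ to be the integer part of a small multiple of $\log(1/\eta)$.
\end{proof}

\section{Existence of K\"ahler-Einstein metrics on nearby varieties}\label{s3}

A matrix $T\in\mathfrak{gl}_{N+1}$ defines a vector field $\xi_T=\sum T_{ij}a_j\partial_i$, which acts on polynomials. The infinitesimal action at $z$ is the linear map
$$D_z:T\longmapsto(1-z)\circ\xi_T\circ z.$$
Its kernel consists of the $T$ for which $\xi_T$ is tangent to $X_z$. Let $\gamma(z)$ be the minimum of $1$ and the non-zero singular values of $D_z$.

\begin{thm}\label{perturb}
There is $A_0$ with the following property. Let $x\in\K$ and $z\in Z_0$, and suppose that $\e$ is small and
$$|x-z|\le\e\le\gamma(z)^{A_0}.$$
Then $X_z$ is KE, and the map of Lemma \ref{charts}(2) gives a complex $C\e^c$-comparison from $X_x$ to $X_z$.
\end{thm}

\subsection{Two lemmas on vector fields}

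The first lemma is a quantitative form of Matsushima's argument. For a real function $f$ put $\xi_f=g^{i\bar j}f_{\bar j}\partial_i$.

\begin{lem}\label{mats}
Let $x\in\K$. The non-zero eigenvalues of $-\Delta$ on $X_x$ are at least $1$. Let $f$ be a real sum of eigenfunctions with eigenvalues in $[1,1+\kappa]$, where $\kappa\le1$, and suppose $\|f\|_2=1$. Then there is a matrix $T$ with
$$|T|\le C,\qquad\int|\xi_T-\xi_f|_\theta^2\,dm\le C\kappa,\qquad|D_xT|\le C\sqrt\kappa.$$
\end{lem}

\begin{proof}
For any finite sum $f$ of eigenfunctions, integrate the identity $g^{j\bar k}\nabla_jf_{\bar k\bar l}=(\Delta f+f)_{\bar l}$ against $\chi_\eta^2\bar\partial f$ and let $\eta\to0$. Since $\nabla f$ is bounded, we obtain
$$\|\bar\partial\xi_f\|_2^2=\int\Delta f\,(\Delta f+f)\,dm.$$
This proves the first claim, and gives $\|\bar\partial\xi_f\|_2^2\le2\kappa$ in our case.

Let $s_i$ be the coordinate sections. Since $L$ has curvature $\ell\omega$, we have $\bar\partial(\nabla_{\xi_f}s_i+\ell fs_i)=\nabla_{\bar\partial\xi_f}s_i$. By Lemma \ref{grad} and (\ref{hor}),
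$$\nabla_{\xi_f}s_i+\ell fs_i=\sum_jT_{ij}s_j+r_i,\qquad|T|\le C,\quad\|r_i\|_2\le C\sqrt\kappa.$$
The difference $\xi_f-\xi_T$ is represented in homogeneous coordinates by $(r_i)$, which gives the second estimate. For $Q\in I_x$, differentiating $Q(s)=0$ and using Euler's identity gives $(\xi_TQ)(s)=-\sum\partial_iQ(s)\,r_i$. The third estimate follows from (\ref{ideal}).
\end{proof}

The second lemma is the vanishing of the Futaki invariant, for potentials that are only bounded.

\begin{lem}\label{futaki}
Let $z\in Z$, and let $\psi$ be a bounded $\theta$-psh function on $X_z$ with $\MA(\psi)=e^{h-\psi}\mu_z$. Suppose that $h$ is the sum of a constant and a function in $C_c^\infty(X_z^{reg})$. Then $\int\xi_T(h)\MA(\psi)=0$ for all $T\in\ker D_z$.
\end{lem}

\begin{proof}
Constants in this proof need not be uniform. Put $g_s=\exp(sT)$ for $s\in\C$, and define $\psi_s$ by $e^{-\psi_s}\mu_z=g_s^*(e^{-\psi}\mu_z)$. With $\nu=\MA(\psi)$ and $u_s=\psi_s-\psi$ we have
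$$\nu_s:=\MA(\psi_s)=g_s^*\nu=e^{h\circ g_s-h-u_s}\nu.$$

For each $a$, the function $s\mapsto\psi(g_sa)+C|s|^2$ is bounded and subharmonic on $|s|<2$. Its Dirichlet energy on $|s|<1$ is therefore bounded, and so
$$\int_{|t|<1/2}|\psi(g_{t+s}a)-\psi(g_ta)|^2\le C|s|^2$$
for small $s$. Integrate in $a$, and use that $g_t^*\mu_z$ is comparable to $\mu_z$ and that $\psi_s-\psi\circ g_s=O(|s|)$. This gives $\|u_s\|_{L^2(\nu)}=O(|s|)$.

Let $\mathcal E$ be the Monge-Amp\`ere energy. Up to a constant factor, $\mathcal E(\psi_s)-\mathcal E(\psi)$ equals $\log|\lambda(g_s)|$, where $\lambda$ is the algebraic character of $\Aut_0(X_z)$ on the Deligne pairing $\langle L,\dots,L\rangle$. The weights of $\lambda$ are multiples of the Futaki invariants of product test configurations \cite{Ber}. They vanish by K-semistability, so $\lambda$ is trivial. Concavity of $\mathcal E$ now gives
$$\int u_s\,d\nu_s\le0\le\int u_s\,d\nu.$$
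These two integrals differ by $O(|s|^2)$, so $\int u_s\,d\nu=O(|s|^2)$. Expanding $\int d\nu_s=1$ yields $\int(h\circ g_s-h)\,d\nu=O(|s|^2)$, which is the claim.
\end{proof}

\subsection{Proof of Theorem \ref{perturb}}

\emph{Step 1: the parameters.} Let $X=X_x$, with KE data $\omega,\phi,m$. Put $\eta=\e^\tau$, with $\tau>0$ so small that every error of the form $\e^c\eta^{-A}$ below is at most $\eta$. We identify $U=X\cap\{\rho_x>\eta/4\}$ with its image in $X_z$. Functions with compact support in $U$ are regarded as functions on both varieties. Put $\chi=\chi_\eta$. The set $\{\chi\ne1\}$ has measure $O(\e^c)$, for $m$ on $X$ and for $\mu_z$ on $X_z$.

On $U$, let $\tilde\omega=\theta+dd^c\phi$ be computed on $X_z$. Let $\tilde\Delta$ be its Laplacian and $\tilde m=\tilde\omega^n/\int\theta^n$. By Lemma \ref{charts}, $\tilde\omega$ is a K\"ahler form, and its metric is $(1+O(\e^c))g$. Both $\tilde m$ and $e^{-\phi}\mu_z$ equal $(1+O(\e^c))m$, and $\tilde\Delta\chi=\Delta\chi+O(\e^c)$. So Proposition \ref{cap} holds for $\tilde\omega$ as well.

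Let $\sigma$ be a positive power of $\e$, with exponent so small that the terms $O(\e^c)$ in Steps 1--3 are at most $\sigma^2$. Put $\kappa=\sigma^{1/(2n)}$, and choose $A_0$ so large that the hypothesis implies
\begin{equation}\label{gap}
\gamma(z)\ge\kappa^{1/4}.
\end{equation}

Let $H$ be the real span of the eigenfunctions on $X$ with eigenvalues in $[1,1+\kappa]$, and let $\Pi$ be the orthogonal projection onto $\R\oplus H$. By (\ref{eig}) there is a constant $\eta_0$ such that $\chi_0:=\chi_{\eta_0}$ satisfies $\|(1-\chi_0)f\|_2\le\frac18\|f\|_2$ on $\R\oplus H$. Then the map
\begin{equation}\label{iso}
\R\oplus H\to\R\oplus H,\qquad(t,f)\mapsto\Pi(t\chi+\chi_0f),
\end{equation}
has an inverse of norm at most $2$. Note that $\chi\chi_0=\chi_0$.

\medskip\noindent\emph{Step 2: the map.} For a constant $\Lambda$ let
$$\mathcal B=\{u\in L^1(X_z,\mu_z):\ |u|\le\Lambda,\ \ \|\chi u\|_2\le\sigma,\ \ \Pi(\chi u)=0\}.$$
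For $u\in\mathcal B$, let $\psi$ be the solution on $X_z$ of
$$\MA(\psi)=e^{b-\chi\phi-u}\mu_z,\qquad\sup\psi=0,$$
where the constant $b$ makes the right side a probability measure \cite{EGZ}. Define
$$u^+=\psi-\chi\phi-t-\chi_0f,$$
where $(t,f)\in\R\oplus H$ is determined by $\Pi(\chi u^+)=0$.

Since $\int\chi u\,dm=0$, we have $e^{-b}=\int e^{-\chi u}dm+O(\e^c)=1+O(\sigma^2)$, with constants depending on $\Lambda$. Also $\int e^{-2u}d\mu_z\le C+Ce^{2\Lambda}\sigma^2$. So if $\e$ is small in terms of $\Lambda$, Proposition \ref{app}(2) bounds $\|\psi\|_\infty$ independently of $\Lambda$. The same then holds for $\|u^+\|_\infty$. We fix $\Lambda$ to be this last bound.

\medskip\noindent\emph{Step 3: the main estimate.} On $U$ put $v=\psi-\phi$. Then
$$(\tilde\omega+dd^cv)^n=e^{-w}\tilde\omega^n,\qquad w=u-b-(1-\chi)\phi+O(\e^c).$$
The arithmetic-geometric mean inequality holds for bounded potentials \cite{Din}. It gives $\tilde\Delta v\ge n(e^{-w/n}-1)\ge-w$. Thus $\nu=(\tilde\Delta v+w)\tilde m$ is a positive measure, and by Proposition \ref{cap},
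$$\int\chi\,d\nu=\int(v\tilde\Delta\chi+\chi w)\,d\tilde m=O(\sigma^2).$$

Since $v$ is bounded and $\tilde\Delta v\ge-n$, the Caccioppoli inequality with the cutoff $\chi_{\eta/2}$ bounds the $L^2$ norm of $\nabla v$ on the support of $\chi$. Expanding $\tilde\Delta(\chi v)$ and using Proposition \ref{cap} again, we see that the measure
$$\tilde\Delta(\chi v)\,\tilde m+\chi u\,m$$
has total variation $O(\sigma^2)$. Pair it with $Gk$, where $k$ is a bounded function of mean zero on $X$, and integrate by parts. Replacing the Dirichlet form of $\tilde\omega$ by that of $\omega$ costs $O(\e^c)\|\nabla Gk\|_2$. By (\ref{green}) we get
$$\Big|\int\big(\chi v-G(\chi u)\big)k\,dm\Big|\le C\sigma^2\|k\|_{n+1}.$$
Let $t_0=\int\chi v\,dm$. By duality, $\chi v-t_0-G(\chi u)$ has norm $O(\sigma^2)$ in $L^{1+1/n}$. It is uniformly bounded, so its $L^2$ norm is $O(\sigma^{1+1/n})=O(\sigma\kappa^2)$. Hence
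$$\chi u^+=G(\chi u)-(t-t_0)\chi-\chi_0f+r,\qquad\|r\|_2\le C\sigma\kappa^2.$$

Apply $\Pi$. Since $\Pi G(\chi u)=0$, the invertibility of (\ref{iso}) gives $|t-t_0|+\|f\|_2\le C\sigma\kappa^2$. On $\ker\Pi$ the norm of $G$ is at most $(1+\kappa)^{-1}$. Therefore
$$\|\chi u^+\|_2\le\frac{\sigma}{1+\kappa}+C\sigma\kappa^2\le\sigma,$$
and $u^+\in\mathcal B$.

\medskip\noindent\emph{Step 4: the obstruction vanishes.} The set $\mathcal B$ is non-empty, closed and convex in $L^1$. The map $u\mapsto u^+$ is continuous by the stability of the Monge-Amp\`ere equation \cite{EGZ}. Its image is relatively compact, by the compactness of normalized $\theta$-psh functions. Schauder's fixed point theorem gives $u=u^+$, and then
$$\MA(\psi)=e^{b+t+\chi_0f-\psi}\mu_z.$$

Suppose $f\ne0$. Put $f_1=f/\|f\|_2$, and let $T$ be the matrix given for $f_1$ by Lemma \ref{mats}. Then $|D_zT|\le C(\sqrt\kappa+\e)$. By (\ref{gap}) there is $T'\in\ker D_z$ with $|T-T'|\le C\kappa^{1/4}$. On the support of $\chi_0$ the metrics $\omega$ and $\theta$ are uniformly equivalent, and $\MA(\psi)/m-1$ is $O(\sigma)$ in $L^2$. So Lemma \ref{futaki} gives
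$$0=\int_{X_z}\xi_{T'}(\chi_0f_1)\MA(\psi)=\int_X\xi_{f_1}(\chi_0f_1)\,dm+O(\kappa^{1/4}).$$
The last integral equals $-\int\chi_0f_1\Delta f_1\,dm\ge1-\frac18\cdot2$. This is a contradiction for small $\e$. Thus $f=0$, and $\theta+dd^c\psi$ is a KE metric on $X_z$; it is smooth on $X_z^{reg}$ by \cite{BBEGZ}.

\medskip\noindent\emph{Step 5: the comparison.} Lemma \ref{charts}(3) applies to both $\phi$ and $\psi$. Where $\chi=1$, the function $\psi-\phi-t=u$ has $L^2$ norm at most $\sigma$. Let $\eta'=\e^{\tau'}$ with $\tau'$ small. By interpolation, the derivatives of $\psi-\phi$ of orders one to four are at most $\sigma^c\eta'^{-A}$ on $\{\rho_x>\eta'\}$. If $\tau'$ is small enough, this set and the cutoff $\chi_{2\eta'}$ give a complex $C\e^c$-comparison. \qed

\section{Gromov-Hausdorff distance and algebraic distance}\label{s4}

\subsection{Comparisons and Gromov-Hausdorff distance}

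All varieties in $M$ have the same volume, so the inverse of a $\delta$-comparison is a $C\delta$-comparison. The same holds for the composition of two of them, with the product of the cutoffs. Both operations preserve complex comparisons.

\begin{prop}\label{gh}
If there is a $\delta$-comparison from $X$ to $X'$, then $d_{GH}(X,X')\le C\delta^c$. Conversely, if $d_{GH}(X,X')\le\delta$, there is a $C\delta^c$-comparison from $X$ to $X'$.
\end{prop}

\begin{proof}
Take a $\delta$-comparison. By the segment inequality, all pairs $(a,b)$ outside a set of measure $C\delta^{1/2}$ satisfy $\chi(a)\ge\frac12$ and are joined by a minimizing geodesic along which $\int|\nabla\chi|<\frac12$. Such a geodesic stays in $U$. The same holds on $X'$. So outside a set of pairs of measure $C\delta^{1/2}$, we have $a,b\in U$ and
\begin{equation}\label{pairs}
|d'(Fa,Fb)-d(a,b)|\le C\delta.
\end{equation}
Choose $k=\lceil\delta^{-1/8}\rceil$ independent random points of $X$. With probability at least $1-C\delta^{1/4}$, all their pairs satisfy (\ref{pairs}). Put $r=k^{-1/(4n)}$. A given ball of radius $r$ in $X$, or in $X'$, is missed by the points, or by their images, with probability at most $e^{-c\sqrt k}$. Each space is covered by $C\sqrt k$ such balls. We thus find $2r$-dense subsets that are matched as in (\ref{pairs}). This proves the first claim.

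For the converse, represent $X$ and $X'$ by points of $\K$, with functions $\rho$ and $\rho'$. These are uniformly Lipschitz by (\ref{basic}). Let $f:X\to X'$ be a Borel $C\delta$-isometry. Put $\eta=\delta^\tau$ with $\tau$ small, and
$$U_0=\{a\in X:\ \rho(a)>\eta/2,\ \rho'(f(a))>\eta/2\}.$$
By Lemma \ref{charts} there is $r=\eta^A$ with the following property. After dividing distances by $r$, the balls of radius $100$ about $a\in U_0$ and about $f(a)$ are smooth and almost Euclidean in $C^{20}$. We work in this scale. Put $\delta'=\delta/r$, and let $U$ be the open $1$-neighborhood of $U_0$. For $a\in U$ and $b\in B(f(a),1)$ put
$$e(a,b)=\int\big(1-\zeta(d(a,y)^2)\big)\big(d'(b,f(y))^2-d(a,y)^2\big)^2dy.$$

This function is smooth, with bounded derivatives, and $e(a,f(a))=O(\delta'^2)$. Since $f$ is almost an isometry between almost Euclidean balls, the points $f(y)$ are spread in all directions around $f(a)$. Hence $e(a,b)\ge c\,d'(b,f(a))^2-C\delta'^2$, and the Hessian of $e$ in $b$ is uniformly positive near $f(a)$. So $e(a,\cdot)$ has a unique minimum point $F(a)$. It lies within $C\delta'$ of $f(a)$, and $F$ has bounded derivatives by the implicit function theorem.

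Near the diagonal, the function $d'(Fa,Fb)^2-d(a,b)^2$ is $O(\delta')$ and is bounded in $C^8$. So it is $O(\delta'^{1/2})$ in $C^4$. Its Hessian in $b$ on the diagonal is $2(F^*g'-g)$. Thus, in the original scale, $F^*g'-g$ is $O(\delta^c)$ in $C^2$ if $\tau$ is small. The map $F$ is injective, since it is injective on balls of radius $cr$ and is $C\delta$-close to $f$.

The function $\chi=\chi_\eta\cdot(\chi'_\eta\circ F)$ has compact support in $U$, and its energy is $O(\eta^c)$ by Proposition \ref{cap}. It remains to bound the measure of $f^{-1}\{\rho'\le3\eta\}$. The $\eta$-neighborhood of $\{\rho'\le3\eta\}$ lies in $\{\rho'\le C\eta\}$ and has measure $O(\eta^c)$. So $\{\rho'\le3\eta\}$ is covered by $C\eta^{c-2n}$ balls of radius $\eta$. Its preimage is covered by as many balls of radius $3\eta$, and has measure $O(\eta^c)$.
\end{proof}

\subsection{The upper bound}

The function $\gamma$ is not bounded below. The next lemma shows that the hypothesis of Theorem \ref{perturb} can still be met after a small move.

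\begin{lem}\label{select}
Let $Y$ be a compact semialgebraic set and $D_y$ a continuous semialgebraic family of matrices on $Y$. Let $\gamma(y)$ be the minimum of $1$ and the non-zero singular values of $D_y$. For every $y\in Y$ and small $\delta>0$ there are $y'\in Y$ and $\e\le C\delta^c$ with
$$\delta+|y-y'|\le\e\le\gamma(y')^{A_0}.$$
\end{lem}

\begin{proof}
Start with $y_0=y$ and $\e_0=\delta$. If $\e_j\le\gamma(y_j)^{A_0}$, stop. Otherwise let $k$ be the rank of $D_{y_j}$, and apply the \L ojasiewicz inequality to the $k$-th singular value. This gives a point $y_{j+1}$ of smaller rank with $|y_{j+1}-y_j|\le C\e_j^{c/A_0}$. Put $\e_{j+1}=\e_j+C\e_j^{c/A_0}$. The rank drops at each step, so the number of steps is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{refined}]
(1) Choose $x,y\in\K$ over $p,q$, and let
$$Y=\{(z,w)\in Z_0\times Z_0:\ \pi(z)=\pi(w)\}.$$
By the \L ojasiewicz inequality, $(x,y)$ is within $C\delta^c$ of $Y$. Apply Lemma \ref{select} to $D_z\oplus D_w$. We get $(z,w)\in Y$ and $\e\le C\delta^c$ such that both $(x,z)$ and $(y,w)$ satisfy the hypothesis of Theorem \ref{perturb}. So $X_z$ and $X_w$ are KE, hence K-polystable. Since $\pi(z)=\pi(w)$, they are isomorphic, and by \cite{BBEGZ} the isomorphism can be chosen to be an isometry. Compose it with the two comparisons given by Theorem \ref{perturb}.

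(2) Write $X=X_p$ and $X'=X_q$. The complex linear part of $dF$ induces, after normalization, a unitary isomorphism $K_X\to F^*K_{X'}$ on $U$. The two connections differ by $O(\delta)$. By Lemma \ref{grad}, for a unit section $s\in H_k$ the section $\chi s$, regarded on $X'$, satisfies $\|\bar\partial(\chi s)\|_2\le C_k\delta^{1/2}$. By (\ref{hor}) we obtain almost isometric maps $H^0(X,L^k)\to H^0(X',L^k)$ for $1\le k\le n+1$, and likewise in the other direction. Higher cohomology vanishes, so $X$ and $X'$ have the same Hilbert polynomial.

Let the basis $s_i$ define $x\in\K$. By the Gram-Schmidt process there is an orthonormal basis $s_i'$ on $X'$ with $\|s_i'-\chi s_i\|_2\le C\delta^{1/2}$. It defines $x'\in\K$. For a unit $Q\in I_x$ we have $Q(\chi s)=0$, so $\|Q(s')\|_2\le C\delta^{1/2}$. By (\ref{ideal}), $|x-x'|\le C\delta^{1/2}$. The claim follows because $\pi$ is H\"older continuous on $Z_0$.
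\end{proof}

Theorem \ref{refined}(1) and Proposition \ref{gh} prove (\ref{upper}) when $d_M(p,q)$ is small. The diameter bound gives it in the remaining case.

\subsection{Isometric varieties and the lower bound}

Let $\I\subset M\times M$ be the set of pairs $(p,q)$ such that $X_p$ and $X_q$ are isometric. It is closed by (\ref{upper}). We shall use the following observation several times. On a KE manifold with $\mathrm{Ric}\,\omega=\omega$, contracting the curvature tensor with $\omega$ gives a fixed non-zero multiple of $J$. Hence every endomorphism $S$ of the tangent bundle satisfies
\begin{equation}\label{comm}
|[J,S]|\le C|\nabla^2S|.
\end{equation}

\begin{lem}\label{conj}
Let $X$ be a KE variety in $M$, and let $J'$ be a parallel orthogonal complex structure on $X^{reg}$. Then $J'$ is the complex structure of a KE variety $X'$ in $M$ isometric to $X$. Moreover, $\I$ is semialgebraic and its equivalence classes have at most $2^n$ elements.
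\end{lem}

\begin{proof}
The group $\Gamma=\pi_1(X^{reg})$ is finite \cite{Br}. Let $Y\to X$ be the corresponding quasi-\'etale Galois cover. By \cite{DGP}, a KE $\Q$-Fano variety has a quasi-\'etale cover which is an isometric product of KE $\Q$-Fano varieties with stable tangent sheaves. So $Y$ itself is such a product $\prod Y_i$.

The structure $J'$ commutes with the curvature tensor. Contracting with the K\"ahler form of $Y_i$ shows that $J'$ preserves $TY_i$ and commutes with $J$. Thus $-JJ'$ is a parallel complex linear involution of each $TY_i$, and by stability it equals $\pm1$ there. Grouping the factors by sign gives $Y=Y_+\times Y_-$, where one factor may be a point. The group $\Gamma$ preserves $J'$, so it acts by pairs of automorphisms of $Y_+$ and $Y_-$. We obtain
\begin{equation}\label{quot}
X=(Y_+\times Y_-)/\Gamma,\qquad X'=(Y_+\times\overline{Y_-})/\Gamma.
\end{equation}
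Both actions are free in codimension one, so $X'$ has the required properties.

By Theorem \ref{gss}(1), an isometry between two varieties in $M$ restricts to a Riemannian isometry of their regular loci. If it preserves the complex structures, it is an isomorphism by normality. By (\ref{comm}), any two parallel orthogonal complex structures commute. So the involutions $-JJ'$ are simultaneously diagonalizable on one tangent space, and there are at most $2^n$ of them.

We have shown that every isometric pair has the form (\ref{quot}). Conversely, suppose that $X,X',Y_\pm$ are K-polystable and related by (\ref{quot}), with $\Gamma\subset\Aut(Y_+)\times\Aut(Y_-)$ finite and acting freely in codimension one. By uniqueness, the KE metric of $X$ pulls back to a product metric. It therefore descends to a KE metric on $X'$, and the pair is isometric.

Let $n_\pm$ and $V_\pm$ be the dimensions and volumes of $Y_\pm$. Then $|\Gamma|V=\binom{n}{n_+}V_+V_-$, and $V_\pm\le(n_\pm+1)^{n_\pm}$ by \cite{Liu}. So $|\Gamma|$ is bounded above and $V_\pm$ is bounded below. By \cite{Jia}, the $Y_\pm$ form a bounded family. Embed all the varieties by one sufficiently divisible anticanonical power. Then $\Gamma$ is a bounded list of pairs of matrices, and the quotient maps in (\ref{quot}) are given by bilinear forms. The following conditions are first order over $\R$: the forms define a map onto the given variety whose fibers are the $\Gamma$-orbits; the action is free in codimension one; the Hilbert points have closed orbits. Complex conjugation is semialgebraic. So $\I$ is semialgebraic by the Tarski-Seidenberg theorem.
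\end{proof}

\begin{prop}\label{lower}
If $d_{GH}(X_p,X_q)\le\delta$, there is $(p',q')\in\I$ with $d_M(p,p')+d_M(q,q')\le C\delta^c$.
\end{prop}

\begin{proof}
Write $X=X_p=X_x$ with $x\in\K$. By Proposition \ref{gh}, after replacing $\delta$ by $C\delta^c$, we have a $\delta$-comparison $(U,F,\chi)$ from $X$ to $X_q$. Let $J'$ be the pull-back to $U$ of the complex structure of $X_q$. Then $\nabla J'$ and $\nabla^2J'$ are $O(\delta)$, so $[J,J']=O(\delta)$ by (\ref{comm}). Let $P$ be the complex linear part of $-JJ'$. The tensors
$$J'-JP,\qquad P^2-1,\qquad P-P^*,\qquad\nabla P$$
are all $O(\delta)$. We also let endomorphisms act on $(1,0)$-forms, by duality.

\medskip\noindent\emph{Step 1: approximating $P$ by a rational tensor.} Let $\alpha_i$ be a basis of $H^0(\P^N,\Omega^1(2))$. These forms generate $\Omega^1(2)$ and are bounded on $X$. The sum of the squared norms of their $n$-fold wedge products is comparable to $\theta^n/\omega^n$, which has integral one. So, after renumbering, $W=\alpha_1\wedge\dots\wedge\alpha_n$ satisfies $\|W\|_2\ge c$. Put $R=W^\ell\in H_{2n\ell-1}$. Then $|R|\le C$ and $\|R\|_2\ge c$.

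Cramer's rule gives $W\cdot P\alpha_i=\sum_{j\le n}W_{ij}\alpha_j$, where $W_{ij}$ is obtained from $W$ by replacing $\alpha_j$ with $P\alpha_i$. The sections $\chi W^{\ell-1}W_{ij}$ of $L^{2n\ell-1}$ are bounded, and their $\bar\partial$ is $O(\delta^{1/2})$ in $L^2$. By (\ref{hor}) and (\ref{ideal}), they are within $C\delta^{1/2}$ of polynomials $Q_{ij}$ with bounded coefficients. Represent $R$ by such a polynomial too, and put $\beta_i=\sum_jQ_{ij}\alpha_j$. Then
\begin{equation}\label{rat}
\int|\chi R\,P\alpha_i-\beta_i|_\theta^2\,dm\le C\delta.
\end{equation}

\medskip\noindent\emph{Step 2: a holomorphic tensor on a nearby variety.} By Lemma \ref{charts}(3), $|P|_\theta\le C_1\rho^{-A_1}$ for some constants $C_1,A_1$. Let $z$ range over $Z_0$, and let $(R',\beta')$ range over a fixed closed ball of coefficients containing $(R,\beta)$. For $a\in X_z^{reg}$ define
$$\Phi(z,R',\beta',a)=\rho_z(a)\min_E\sum_i|R'E\alpha_i-\beta_i'|_\theta.$$
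Here the forms are restricted to $T_aX_z$, and $E$ ranges over the complex endomorphisms of this space with $|E|_\theta\le C_1\rho_z(a)^{-A_1}$. Extended by zero at singular points, $\Phi$ is continuous and semialgebraic. So is $\max_a\Phi$, because $X_z$ is Hausdorff continuous in $z$.

Taking $E=\chi P$ and using (\ref{rat}), we get $\|\Phi(x,R,\beta,\cdot)\|_2\le C\delta^{1/2}$. H\"older continuity of $\Phi$ and the lower bound on volumes of balls give $\max_a\Phi(x,R,\beta,a)\le C\delta^c$. Apply the \L ojasiewicz inequality, and then Lemma \ref{select} on $Y=\{\max_a\Phi=0\}$. We obtain $(z,R',\beta')\in Y$ within $C\delta^c$ of $(x,R,\beta)$ such that Theorem \ref{perturb} applies to $(x,z)$ with $\e\le C\delta^c$. Thus $X_z$ is KE, and we identify large open subsets of $X$ and $X_z$ by the resulting comparison.

The polynomial $R'$ does not vanish identically on $X_z$. Off its zero set, the equations $E\alpha_i=\beta_i'/R'$ define a holomorphic endomorphism of $TX_z^{reg}$ with $|E|_\theta\le C_1\rho^{-A_1}$. By this bound it extends to $X_z^{reg}$. The set where $|R|\ge c$ and $\rho\ge c$ has measure at least $c$. Hence (\ref{rat}) shows that
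\begin{equation}\label{EP}
|E-P|\le C\delta^c\quad\text{on a set of measure at least }c.
\end{equation}

\medskip\noindent\emph{Step 3: $E$ is parallel.} Since $X_z$ is KE, the Bochner formula gives $\Delta|E|^2=|\nabla E|^2$ and shows that $v=\log(1+|E|^2)$ is subharmonic on $X_z^{reg}$. Proposition \ref{cap} holds on $X_z$ after a linear change of coordinates. With constants that may depend on $z$, the Caccioppoli inequality gives
$$\int\chi_\eta^2|\nabla v|^2dm\le4\int v^2|\nabla\chi_\eta|^2dm\le C(\log\eta)^2\eta^c\longrightarrow0\qquad(\eta\to0).$$
So $|E|$ is constant and $\nabla E=0$.

\medskip\noindent\emph{Step 4: conclusion.} By (\ref{EP}), $E$ is within $C\delta^c$ of a self-adjoint involution at one point, hence at every point. So $P'=\mathrm{sign}(E+E^*)$ is a parallel self-adjoint involution with $|P'-E|\le C\delta^c$. By Lemma \ref{conj}, $J''=J_zP'$ is the complex structure of a variety $X''$ in $M$ isometric to $X_z$.

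By composition we get a $\delta_1$-comparison from $X''$ to $X_q$, with cutoff $\chi''$ and $\delta_1=C\delta^c$. On its domain put $e=|J'-J''|$. After adjusting the constants in $\delta_1$, we have $|\nabla e|\le\delta_1$, and by (\ref{EP}) $e\le\delta_1$ on a set of measure at least $c$. The Poincar\'e inequality gives $\|\chi''e\|_2\le C\delta_1^{1/2}$. Multiply $\chi''$ by $1-\zeta(e/\delta_1^{1/4})$ and restrict to $\{e<3\delta_1^{1/4}\}$. This produces a complex $C\delta_1^{1/4}$-comparison. By Theorem \ref{refined}(2), the points $p'=\pi(z)$ and $q'=[X'']$ have the required properties.
\end{proof}

\subsection{End of the proofs of Theorem \ref{main} and Corollary \ref{family}}

The set $\I$ is a closed semialgebraic equivalence relation on the compact set $M$. By \cite{Bru}, there is a continuous semialgebraic map $\Psi$ from $M$ to a Euclidean space whose fibers are the classes of $\I$. These have at most $2^n$ points by Lemma \ref{conj}.

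Proposition \ref{lower} and the H\"older continuity of $\Psi$ give the first inequality in (\ref{two}). For the second, the \L ojasiewicz inequality provides $(p',q')\in\I$ within $C|\Psi(p)-\Psi(q)|^c$ of $(p,q)$. Apply (\ref{upper}) to $(p,p')$ and $(q,q')$. This proves Theorem \ref{main}.

In Corollary \ref{family}, the fibers near $X_0$ are K-semistable, and they are K-stable if $\Aut(X_0)$ is discrete \cite{Xu}. The family defines a holomorphic map $t\mapsto p(t)\in M$ with $X_{p(t)}=\hat X_t$, so the upper bound follows from (\ref{upper}). If this map is not constant, then $d_M(p(t),p(0))\ge c|t|^k$ for some $k$ and all small $t$. Since the fibers of $\Psi$ are finite, the \L ojasiewicz inequality gives $|\Psi(q)-\Psi(p(0))|\ge c\,d_M(q,p(0))^A$ for $q$ near $p(0)$. The lower bound now follows from (\ref{two}). \qed

\section*{Appendix}

Here we prove Proposition \ref{app}. Estimates of this kind over a disc are due to Di Nezza, Guedj and Guenancia \cite{DGG}. To treat a base of any dimension we use Viehweg's fiber product trick. Lemma \ref{charts}(1),(2) hold on any compact semialgebraic subset of $Z$, and we use them on a neighborhood of $Z_0$.

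\begin{proof}[Proof of Proposition \ref{app}]
(1) Pull the family back to a resolution $B$ of an irreducible component of $Z$. By compactness it suffices to work near a point $b_0\in B$. Using a local algebraic frame of $I_b$, choose a minor $Q_b$ that does not vanish identically on $X_{b_0}$. Then $|Q_b|^2\le C\rho_b$. Fix a rational $s>0$ such that $(X_{b_0},s\,\mathrm{div}\,Q_{b_0})$ is klt.

For each $k$, the product of $k$ copies of this pair is klt. Apply inversion of adjunction \cite[Theorem 5.50]{KM} along a flag of smooth subvarieties through $b_0$. It shows that the $k$-th fiber power of the family, with the corresponding boundary, is klt near the fiber over $b_0$. By Fubini's theorem, the function
$$\mathcal N(b)=\int_{X_b}\rho_b^{-s}d\mu_b$$
is in $L^k$ on a neighborhood of $b_0$.

By Lemma \ref{charts}(2) there is $A$ such that, whenever $|b-b'|\le\eta^A$,
$$\mu_b\{\eta\le\rho\le2\eta\}\le2\mu_{b'}\{\rho\le4\eta\}\le C\eta^s\mathcal N(b').$$
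Fix $k\ge4A\dim B/s$. For $b$ near $b_0$, some $b'$ in this ball satisfies $\mathcal N(b')\le C\eta^{-2A\dim B/k}\le C\eta^{-s/2}$. Summing over dyadic values of $\eta$ proves (1).

(2) By (1), Lemma \ref{charts}(1) and H\"older's inequality, $h\mu_z/\theta^n$ is bounded in $L^{1+c}(\theta^n)$. By the uniform Ko\l odziej estimate \cite[Theorem A]{DGG}, applied on a resolution of $X_z$, it remains to show that
\begin{equation}\label{skoda}
\int_{X_z}e^{-c\psi}\theta^n\le C\qquad\text{for all $\theta$-psh $\psi$ with }\sup\psi=0.\tag{A.1}
\end{equation}

We work near a point $z_0\in Z_0$. There are finitely many linear projections $\varpi:X_z\to\P^n$, finite for all $z$ near $z_0$, such that $\theta^n\le C\sum_\varpi\varpi^*\omega_{FS}^n$. Fix one of them. After adding a uniformly bounded function, we may assume that $\psi$ is $\ell^{-1}\varpi^*\omega_{FS}$-psh with supremum zero. Let $\psi_{\max}$ and $\psi_\Sigma$ be the maximum and the sum of $\psi$ over the fibers of $\varpi$. Both are $C\omega_{FS}$-psh on $\P^n$.

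Choose a small ball over which $\varpi$ is unramified for all $z$ near $z_0$. Since $\sup\psi_{\max}=0$, we have $\psi\ge-C$ at some point of some sheet over this ball. The sheets are joined by chains of coordinate balls in the connected manifold $X_{z_0}^{reg}$, and these chains persist for nearby $z$. The mean value inequality along the chains bounds $\psi$ in $L^1$ on every sheet. Thus $\sup\psi_\Sigma\ge-C$, and Skoda's uniform integrability theorem on $\P^n$ gives $\int e^{-c\psi_\Sigma}\omega_{FS}^n\le C$. Since $\psi\ge\psi_\Sigma\circ\varpi$, this proves (\ref{skoda}).
\end{proof}

\end{document}
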